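\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}

\title[Non-flat essential Lorentzian manifolds]{Counterexamples to the Lorentzian Lichnerowicz conjecture in finite differentiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed Lorentzian manifolds that have an essential conformal flow and nowhere vanishing conformal curvature. The metrics are of class $C^{3,1/2}$ in dimension three and $C^{2,1/2}$ in every higher dimension, so the Cotton or Weyl tensor is classically defined and H\"older continuous. The Lorentzian Lichnerowicz conjecture is therefore false in these classes. We also give real-analytic closed Lorentzian manifolds that are essential but not strongly essential, and a strongly essential, nowhere conformally flat metric of class $C^{1,1/3}$ on the three-torus.
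\end{abstract}

\maketitle

\section{Introduction}

A group of conformal transformations is essential when no rescaling of the metric turns it into a group of isometries. For closed Riemannian manifolds, Ferrand \cite{Fe} and Obata \cite{Ob} showed that this only happens on the round sphere. Closed Lorentzian manifolds with essential conformal group come in many topological types \cite{Fr05}, but all the known ones are conformally flat. The \emph{Lorentzian Lichnerowicz conjecture}, which goes back to D'Ambra and Gromov \cite{DG}, says that this must be so in every dimension $n\geq 3$. Frances \cite{Fr15} disproved the corresponding statement in all signatures $(p,q)$ with $p,q\geq 2$.

The evidence in Lorentzian signature has so far been positive. The conjecture is known for the identity component of the conformal group of an analytic three-manifold \cite{FM}, for simply connected analytic manifolds \cite{MP}, for essential actions of simple Lie groups \cite{Pec}, and in a locally homogeneous setting \cite{LMZ}. Recently, Dumitrescu, Frances, Melnick, Pecastaing, and Zeghib \cite{DFMPZ} proved that conformal vector fields on non-flat closed analytic Lorentzian manifolds are locally inessential. These results concern smooth or analytic metrics. The statement of the conjecture, on the other hand, needs only enough derivatives to define the obstruction to flatness: two for the Weyl tensor when $n\geq4$, and three for the Cotton tensor when $n=3$.

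We show that with this many derivatives the conjecture is false, as is its version for vector fields \cite[Conjecture 2]{DFMPZ}. Our main result, Theorem \ref{main}, gives a closed Lorentzian $n$-manifold for each $n\geq 3$, of class $C^{3,1/2}$ if $n=3$ and $C^{2,1/2}$ if $n\geq4$, whose conformal curvature vanishes nowhere and which has a conformal flow preserving no $C^1$ metric in the conformal class. This flow does preserve a metric of class $C^{1/2}$. In Theorem \ref{torus}, at the cost of some regularity, we get a non-flat example with no continuous invariant metric either. In Theorem \ref{weak}, we show that essentiality is strictly weaker than the strong essentiality of \cite{Fr15}, even for analytic Lorentzian structures. To our knowledge, these are the first examples of each kind. We do not settle the conjecture for $C^\infty$ metrics; Section \ref{exponent} explains where the construction stops.

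Theorem \ref{torus} draws on Erickson's idea of a \emph{sprawl} \cite{Er}. The behavior of an automorphism near a fixed point determines the geometry on the whole region swept out by its iterates, and non-flat examples can be made by gluing such regions and deforming them invariantly. We use this idea rather than the theorems of \cite{Er}, which concern smooth Cartan geometries. It resembles the iteration in Lemma \ref{sprawl}, which rules out an invariant metric, and it appears in Section \ref{gluing}, where we glue two sprawls into a closed manifold. Two other ideas are borrowed. Twisting a Fuchsian group by a cocycle to get a rough invariant curve is due to Barbot \cite{Ba}, in the setting of flag structures. Improving the regularity of a wave metric by using coordinates adapted to null geodesics is Penrose's device for impulsive waves \cite{Pen}. For a low-regularity counterexample to a local rigidity theorem in a different geometry, see \cite{CM}.

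\section{Preliminaries}\label{prelim}

Throughout, $n\geq3$, and H\"older conditions are meant locally.

\begin{definition}
Let $g$ be a Lorentzian metric of class at least $C^1$ on a closed manifold. A group of conformal transformations is \emph{essential} if it preserves no $C^1$ metric conformal to $g$. It is \emph{strongly essential} if it preserves no finite Borel measure that is positive on all nonempty open sets.
\end{definition}

Asking the invariant metric to be as regular as $g$ would only make essentiality easier to achieve. A strongly essential group preserves no continuous metric in the conformal class.

By the \emph{conformal curvature}, we mean the Weyl tensor if $n\geq4$ and the Cotton tensor if $n=3$. We need it for \emph{pp-waves}
\[-2\,\dd u\,\dd v+H(u,x)\,\dd u^2+|\dd x|^2,\qquad x\in\R^{n-2}.\]
When $H$ is smooth, the only components of the conformal curvature, up to symmetries and sign conventions, are
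\begin{equation}\label{curv}
\begin{aligned}
W_{uiuj}&=-\tfrac12\Big(\partial_i\partial_jH-\tfrac{1}{n-2}\delta_{ij}\,\Delta_xH\Big)&&(n\geq4),\\
C_{xuu}&=-\tfrac12\,\partial_x^3H&&(n=3).
\end{aligned}
\end{equation}

We will use three classical results.
\begin{itemize}
\item \emph{The Ehresmann--Thurston principle} (see \cite{BG}). Let a Lie group $G$ act transitively on $\mathcal X$, and let $\tilde M$ be a regular cover of a closed manifold, with deck group $\tilde\Gamma$. Let $\rho_s:\tilde\Gamma\to G$ be a continuous path of homomorphisms and $D_0:\tilde M\to\mathcal X$ a $\rho_0$-equivariant local diffeomorphism. For small $s$, there are $\rho_s$-equivariant local diffeomorphisms $D_s$, and $D_s\to D_0$ in $C^1$ on compact sets as $s\to0$.
\item \emph{Minimality of horocycle flows} (see \cite{Fu}). If $\Gamma<\SL_2\R$ is a cocompact lattice, then every orbit of the upper unipotent subgroup on $\Gamma\backslash\SL_2\R$ is dense.
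\item \emph{Liouville's theorem.} A conformal diffeomorphism between connected open subsets of the space of null rays in $\R^{2,n}$ is the restriction of a unique element of $\Orth(2,n)$.
\end{itemize}

Finally, we need a standard bootstrap, in the spirit of \cite{CH}.

\begin{lemma}\label{boot}
Let $\Phi$ be a diffeomorphism between open subsets of $\R^n$ carrying metrics $g$ and $g'$ of class $C^{k,1/2}$, with $k\geq2$.
\begin{enumerate}
\item If $\Phi$ is a $C^2$ isometry, then it is of class $C^{k+1,1/2}$.
\item If $k=3$ and $\Phi$ is conformal of class $C^{3,1/2}$, then it is of class $C^{4,1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For an isometry, we have
\[\partial_i\partial_j\Phi^a=\Gamma^l_{ij}\,\partial_l\Phi^a-(\Gamma'^a_{bc}\circ\Phi)\,\partial_i\Phi^b\,\partial_j\Phi^c.\]
The Christoffel symbols are $C^{k-1,1/2}$, so (1) follows by induction on the regularity of $\Phi$. For (2), write $\Phi^*g'=e^{2f}g$, with $f\in C^{2,1/2}$. The Schouten tensors are $C^{1,1/2}$ and satisfy
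\[\nabla\dd f=P-\Phi^*P'+\dd f\otimes\dd f-\tfrac12|\dd f|^2g.\]
Thus $f\in C^{3,1/2}$, and (1) applies to $e^{2f}g$ and $g'$.
\end{proof}

\section{Twisted horocycle flows}

We begin with a non-flat metric whose horocycle flow is isometric, and for which the invariant scale is the distance to an axis. We then twist the fundamental group so that this axis is replaced by a graph that is only H\"older continuous. At first, this makes both the invariant scale and the conformal structure rough. The last step is to find coordinates in which the conformal structure gains derivatives and the scale does not.

\subsection{The set-up and the untwisted example}\label{setup}
Let $V=\R^2$, with standard basis $e_1,e_2$ and determinant form $\omega$, and let $E=\R^{n-2}$. On $V\oplus E\oplus V$, consider the quadratic form
\[Q(p,x,q)=2\,\omega(p,q)+|x|^2\]
of signature $(2,n)$. Let $\mathcal X$ be the space of null rays with $p\neq0$. Every positive function $\sigma$ on the corresponding cone that is homogeneous of degree one gives a Lorentzian metric $Q/\sigma^2$ on $\mathcal X$. We get coordinates $(u,x,v)$ on $\mathcal X$ by setting
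\[p=(\cos u,\sin u),\qquad q=vp-\tfrac12|x|^2(-\sin u,\cos u),\]
and in these coordinates,
\[Q/|p|^2=-2\,\dd u\,\dd v-|x|^2\dd u^2+|\dd x|^2.\]

Let $G<\Orth(Q)$ consist of the elements whose first two components have the form
\[(p,x,q)\mapsto(\gamma p,\ x+Bp,\ *\,),\qquad\gamma\in\SL(V),\ B\in\Hom(V,E).\]
It contains $\SL(V)$, acting by $(\gamma p,x,\gamma q)$, and the maps
\[n_B(p,x,q)=\big(p,\ x+Bp,\ q-B^\dagger(x+\tfrac12Bp)\big),\]
where $\omega(p,B^\dagger x)=\langle Bp,x\rangle$. So every pair $(\gamma,B)$ occurs, and $G$ is transitive on $\mathcal X$. The elements with $(\gamma,B)=(1,0)$ form the one-parameter group
\[\phi^t(p,x,q)=(p,x,q+tp),\]
which is central in $G$. On $\mathcal X$, it is the flow of $X=\partial_v$. In coordinates, each element of $G$ therefore acts by
\begin{equation}\label{form}
(u,x,v)\mapsto\big(u'(u),\ x'(u,x),\ v+c(u,x)\big)
\end{equation}
for smooth functions $u'$, $x'$, and $c$. The one-form $\zeta=\omega(p,\dd p)=|p|^2\dd u$ on the cone is $G$-invariant.

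Let $N$ be the unit sphere of $E$ if $n\geq4$, and the point $1\in E$ if $n=3$. The map
\[D_0:\SL(V)\times N\to\mathcal X,\qquad(h,\theta)\mapsto\R_+\big(he_1,\theta,-\tfrac12he_2\big)\]
is an $\SL(V)$-equivariant diffeomorphism onto the set where $x\in\R_+N$. It identifies $\phi^t$ with right translation by the upper unipotent subgroup. Fix a torsion-free cocompact lattice $\Gamma<\SL(V)$, and put
\[M=(\Gamma\backslash\SL(V))\times N.\]
The metric $|x|^{-2}(Q+|x|^{-2}\zeta^2)$ descends to $M$, and it is not conformally flat by \eqref{curv}. It is, however, preserved by the horocycle flow; metrics of this kind appear in the three-dimensional classification of \cite{Fr20}. We will make the flow essential by moving the axis $x=0$.

\subsection{The invariant graph}
A \emph{cocycle} is a map $\beta:\Gamma\to\Hom(V,E)$ such that
\[\gamma\cdot(p,x)=(\gamma p,x+\beta_\gamma p)\]
is an action of $\Gamma$. It is \emph{trivial} if $\beta_\gamma=B\gamma-B$ for some $B\in\Hom(V,E)$. The group $\Gamma$ is a surface group of genus $m\geq2$, with $2m$ generators and one relation. The space of cocycles thus has dimension at least $(2m-1)\dim\Hom(V,E)$, so we can fix a nontrivial cocycle $\beta$.

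\begin{lemma}\label{graph}
There is a map $\delta:V\setminus\{0\}\to E$ of class $C^{1/2}$, positively homogeneous of degree one, such that $\delta(\gamma p)=\delta(p)+\beta_\gamma p$ for all $\gamma\in\Gamma$.
\end{lemma}
\begin{proof}
By a partition of unity on $\Gamma\backslash\SL(V)$, there is a smooth map $A:\SL(V)\to\Hom(V,E)$ with $A(\gamma h)\gamma=A(h)+\beta_\gamma$. For each left-invariant vector field $Y$, the function $F_Y(h)=(YA)(h)he_1$ is $\Gamma$-invariant, so it is bounded and Lipschitz.

Let $a_t=\operatorname{diag}(e^t,e^{-t})$, with generator $Y$. Since $he_1=e^{-t}ha_te_1$, the limit
\[d(h):=\lim_{t\to\infty}A(ha_t)he_1=A(h)he_1+\int_0^\infty e^{-t}F_Y(ha_t)\,\dd t\]
exists. It satisfies $d(ha_t)=e^td(h)$ and $d(\gamma h)=d(h)+\beta_\gamma he_1$.

Let $b_c$ be the upper unipotent matrix with off-diagonal entry $c$, and let $Y'$ generate these matrices. We have $b_ca_t=a_tb_{ce^{-2t}}$, so
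\[A(hb_ca_t)he_1-A(ha_t)he_1=e^{-t}\int_0^{ce^{-2t}}F_{Y'}(ha_tb_y)\,\dd y\longrightarrow0.\]
Hence $d(hb_c)=d(h)$, and $\delta(he_1):=d(h)$ is well-defined, homogeneous, and equivariant.

Right translation by $a_t$ expands distances by at most $Ce^{2t}$. At two points a distance $\ell$ apart, the integrals in the formula for $d$ therefore differ by at most a constant times $\int_0^\infty e^{-t}\min(1,e^{2t}\ell)\,\dd t=O(\ell^{1/2})$.
\end{proof}

We write $\delta(u)$ for $\delta(\cos u,\sin u)$. If $\delta$ were any more regular, then its behavior at one fixed point would spread over the whole plane under iteration.

\begin{lemma}\label{sprawl}
Let $\frac12<\alpha\leq1$. There is a point $u_0$ at which the estimate $|\delta(u)-\delta(u_0)|=O(|u-u_0|^\alpha)$ fails.
\end{lemma}
\begin{proof}
Suppose it holds at every point. Choose $\gamma\in\Gamma$ with eigenvalues $\mu>1$ and $\mu^{-1}$, and corresponding eigenvectors $f_1$ and $f_2$. Since $\gamma-1$ is invertible, $\beta_\gamma=B\gamma-B$ for some $B$. The map $\delta_0=\delta-B$ is homogeneous and $\gamma$-invariant, so $\delta_0(bf_2)=0$ for all $b\neq0$. For such $b$ and all $a\in\R$, applying $\gamma^{-j}$ gives
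\[\delta_0(af_1+bf_2)=\mu^j\,\delta_0(\mu^{-2j}af_1+bf_2)=O\big(\mu^{j(1-2\alpha)}\big).\]
Letting $j\to\infty$ shows that $\delta=B$. By Lemma \ref{graph}, $\beta$ is then trivial, a contradiction.
\end{proof}

\subsection{The closed manifold and its flow}
Let $\tilde M=\widetilde{\SL}(V)\times N$. This is a regular cover of $M$, whose deck group $\tilde\Gamma$ is the preimage of $\Gamma$ in the universal cover $\widetilde{\SL}(V)$. The group $\tilde\Gamma$ is presented by generators $\gamma_1,\dots,\gamma_{2m}$ and a central generator $z$, with the relation
\[[\gamma_1,\gamma_2]\cdots[\gamma_{2m-1},\gamma_{2m}]=z^e,\qquad e=\pm(m-1)\neq0.\]
We use the same letters for elements of $\tilde\Gamma$ and their images in $\Gamma$.

For $s\in\R$, set $\rho_s(\gamma_i)=\gamma_i\circ n_{s\beta_{\gamma_i}}\in G$. Because $s\beta$ is a cocycle, the product of commutators of these elements acts trivially on $(p,x)$. It is thus equal to $\phi^{\tau(s)}$, where $\tau$ is continuous and $\tau(0)=0$. Setting $\rho_s(z)=\phi^{\tau(s)/e}$, we get a continuous path of homomorphisms $\rho_s:\tilde\Gamma\to G$. The element $\rho_s(\gamma)$ acts on $(p,x)$ by $(\gamma p,x+s\beta_\gamma p)$.

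We regard $D_0$ as a map on $\tilde M$. For small $s$, the Ehresmann--Thurston principle gives $\rho_s$-equivariant local diffeomorphisms $D_s:\tilde M\to\mathcal X$. Since $\phi^t$ is central, $D_s^*X$ descends to a nowhere vanishing vector field $X_s$ on $M$.

The vector $x-s\delta(p)$ is $\rho_s(\tilde\Gamma)$-invariant. For small $s$, it lies in $\R_+N$ on the image under $D_s$ of a compact fundamental set, and hence on the whole image of $D_s$. Writing
\[x-s\delta(p)=r\theta,\qquad r>0,\ \theta\in N,\]
we obtain a continuous map
\[\Psi_s=(p/r,\theta)\circ D_s:\tilde M\to(V\setminus\{0\})\times N.\]
It is constant along $X_s$, and equivariant for the linear action on $V$. In particular, $\theta$ defines a continuous map $M\to N$. Two points have the same image under $\Psi_s$ exactly when their images under $D_s$ have the same coordinates $(u,x)$.

\begin{proposition}\label{integrals}
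For small $s$, the map $\Psi_s$ is surjective, and every continuous $X_s$-invariant function on $M$ is a continuous function of $\theta$.
\end{proposition}
\begin{proof}
Give $\tilde M$ a $\tilde\Gamma$-invariant Riemannian metric. The maps $(u,x)\circ D_s$ are submersions whose fibers are tangent to $X_s$, and they converge in $C^1$ on compact sets as $s\to0$. Using finitely many flow boxes and equivariance, we find $\ell>0$ with the following property for all small $s$: two points within distance $\ell$ that have the same image under $\Psi_s$ lie on the same $X_s$-orbit.

Next, we compare $X_s$ with the horocycle flow $X_0$. For $(h,\theta_0)\in\tilde M$, write $\Psi_s(h,\theta_0)=(P,\theta)$. The vector $h^{-1}P$ is a $\tilde\Gamma$-invariant function of $(h,\theta_0)$, and it tends uniformly to $e_1$ as $s\to0$. Let $k\in\SL(V)$ be the lower triangular matrix with first column $h^{-1}P$, lifted to $\widetilde{\SL}(V)$ near the identity, and put
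\[F_s(h,\theta_0)=(hk,\theta).\]
This map is continuous and commutes with $\tilde\Gamma$. It satisfies $\Psi_0\circ F_s=\Psi_s$, and it tends uniformly to the identity. For small $s$, the induced map on $M$ is homotopic to the identity, so $F_s$ is surjective. Hence $\Psi_s$ is surjective too.

Take $s$ so small that $F_s$ moves points by less than $\ell/3$. If $F_s(y)$ and $F_s(y')$ lie on an $X_0$-orbit segment of length at most $\ell/3$, then $y$ and $y'$ are within distance $\ell$ and have the same image under $\Psi_s$. They thus lie on the same $X_s$-orbit. By surjectivity and subdivision, the same holds for $X_0$-orbit segments of any length.

It follows that a continuous $X_s$-invariant function on $M$ has the form $\psi\circ F_s$, with $\psi$ invariant under $X_0$. The function $\psi$ is continuous because $F_s$ is a continuous surjection of compact Hausdorff spaces. By minimality of the horocycle flow, $\psi$ only depends on the component in $N$.
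\end{proof}

From now on, we fix a small $s\neq0$, replace $\beta$ and $\delta$ by $s\beta$ and $s\delta$, and drop the subscript $s$. Lemmas \ref{graph} and \ref{sprawl} still apply.

For $\varepsilon\in\R$, the tensor $r^{-2}(Q+\varepsilon r^{-2}\zeta^2)$ defines a continuous Lorentzian metric $\hat g_\varepsilon$ on the part of $\mathcal X$ where $r>0$. It is invariant under $\rho(\tilde\Gamma)$ and $\phi^t$, so it gives an $X$-invariant metric on $M$, which we also call $\hat g_\varepsilon$. In coordinates, $\hat g_\varepsilon=|x-\delta(u)|^{-2}g_\varepsilon$, where
\begin{equation}\label{wave}
\begin{gathered}
g_\varepsilon=-2\,\dd u\,\dd v+H(u,x)\,\dd u^2+|\dd x|^2,\\
H(u,x)=\varepsilon|x-\delta(u)|^{-2}-|x|^2.
\end{gathered}
\end{equation}
An element of $\rho(\tilde\Gamma)$, written as in \eqref{form}, multiplies $g_\varepsilon$ by $|\gamma p|^{-2}$, which is the smooth function $\dd u'/\dd u$.

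\begin{proposition}\label{essential}
Let $\frac12<\alpha\leq1$. No $X$-invariant metric on $M$ is locally of the form $\sigma^{-2}g_\varepsilon$ with $\sigma>0$ of class $C^\alpha$.
\end{proposition}
\begin{proof}
By Proposition \ref{integrals}, such a metric equals $\psi(\theta)^{-2}\hat g_\varepsilon$ for a positive continuous function $\psi$ on $N$. Thus
\[\sigma(u,x)=\psi(\theta)\,|x-\delta(u)|.\]
Since $\Psi$ is surjective, this function is of class $C^\alpha$ on the whole set where $x-\delta(u)\in\R_+N$.

Fix $u_0$. For $u$ near $u_0$, write $\delta(u)-\delta(u_0)=c\,\theta$ with $c\in\R$ and $\theta\in N$, and put $x=\delta(u)+\theta$. Then $x-\delta(u_0)=(1+c)\theta$, so
\[\sigma(u_0,x)-\sigma(u,x)=c\,\psi(\theta).\]
The points $(u,x)$ and $(u_0,x)$ stay in a compact subset of the domain of $\sigma$, and $\psi$ is bounded below. Therefore $|c|=O(|u-u_0|^\alpha)$. Since $u_0$ was arbitrary, this contradicts Lemma \ref{sprawl}.
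\end{proof}

\subsection{Gaining derivatives}
For $\varepsilon\neq0$, the metric \eqref{wave} is only $C^{1/2}$ in the coordinates $(u,x,v)$. The roughness is confined to the variable $u$, though, and we can integrate in that variable.

Let $\mathcal S^k$ be the class of functions $f(u,\xi)$, with $\xi\in E$, such that $\partial_u^j\partial_\xi^\nu f$ exists and is $C^{1/2}$ for all $j\leq k$ and all multi-indices $\nu$. This class is contained in $C^{k,1/2}$. It is closed under $\partial_\xi$, products, and reciprocals of positive functions, and integration in $u$ takes it to $\mathcal S^{k+1}$. Note that $H\in\mathcal S^0$. Put
\[k_3=3,\qquad k_n=2\quad(n\geq4).\]

\begin{proposition}\label{atlas}
There is an atlas on $M$ of class $C^{k_n+1,1/2}$, which is $C^1$-compatible with the original one, with the following properties.
\begin{enumerate}
\item In each chart, $X$ is a coordinate vector field.
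\item In each chart, some multiple of $g_\varepsilon$ by a positive $C^1$ function is of class $C^{k_n,1/2}$.
\item If $\varepsilon\neq0$, then the conformal curvature of these metrics vanishes nowhere.
\end{enumerate}
\end{proposition}
\begin{proof}
We first construct charts that work for $n\geq4$, then improve them for $n=3$, and finally compute the curvature.

Near a given point with $u=u_0$, let $x(u,\xi)$ and $S(u,\xi)$ solve
\[x_{uu}=\tfrac12\nabla_xH(u,x),\qquad S_u=\tfrac12\big(|x_u|^2+H(u,x)\big),\]
with $x=\xi$, $x_u=0$, and $S=0$ at $u=u_0$. The solution $x$ depends smoothly on $\xi$, and its $\xi$-derivatives satisfy the differentiated equations. Since $H\in\mathcal S^0$, these equations give $x\in\mathcal S^2$ and $S\in\mathcal S^1$. Thus
\[R(u,\xi,w)=\big(u,\ x(u,\xi),\ w+S(u,\xi)\big)\]
is a local $C^1$ diffeomorphism taking $\partial_w$ to $X$.

The coefficient of $\dd u^2$ in $R^*g_\varepsilon$ is $-2S_u+H+|x_u|^2=0$. The coefficient of $2\,\dd u\,\dd\xi^i$ is $\langle x_u,x_{\xi^i}\rangle-S_{\xi^i}$. This vanishes at $u_0$, and its $u$-derivative is zero by the differential equations. Hence
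\begin{equation}\label{rosen}
R^*g_\varepsilon=-2\,\dd u\,\dd w+a_{ij}\,\dd\xi^i\dd\xi^j,\qquad a_{ij}=\langle x_{\xi^i},x_{\xi^j}\rangle\in\mathcal S^2.
\end{equation}

Composing the maps $R$ with local inverses of $D$ gives charts on $M$. A transition map has the form $\Phi=R'^{-1}\circ\rho(\gamma)\circ R$. By \eqref{form},
\[\Phi(u,\xi,w)=\big(u'(u),\ \xi'(u,\xi),\ w+T(u,\xi)\big).\]
Here $u'$ is smooth and $T$ is $C^1$. The map $\xi'$ is $C^{2,1/2}$, because each $(u,\xi)\mapsto(u,x(u,\xi))$ is a $C^{2,1/2}$ diffeomorphism. With $\lambda=\dd u'/\dd u$, we have $\Phi^*R'^*g_\varepsilon=\lambda R^*g_\varepsilon$, which says that
\[2\lambda\,\dd u\,\dd T=a'_{ij}\,\dd\xi'^i\dd\xi'^j-\lambda\,a_{ij}\,\dd\xi^i\dd\xi^j.\]
The right side has $C^{1,1/2}$ coefficients in the coordinates $(u,\xi)$, and it determines $\dd T$. So $T$, and hence $\Phi$, is $C^{2,1/2}$. Lemma \ref{boot}(1), applied to $\lambda R^*g_\varepsilon$ and $R'^*g_\varepsilon$, now shows that $\Phi$ is $C^{3,1/2}$. This proves (1) and (2) for $n\geq4$.

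For $n=3$, write $a=a_{11}$, and put
\[U(u,\xi)=\int_{u_0}^ua(y,\xi)^{-1}\,\dd y\in\mathcal S^3.\]
The map $(u,\xi,w)\mapsto(U,\xi,w)$ is a $C^{3,1/2}$ change of coordinates, and
\begin{equation}\label{three}
a^{-1}R^*g_\varepsilon=\dd\xi^2-2(\dd U-U_\xi\,\dd\xi)\,\dd w.
\end{equation}
Since $U_\xi\in\mathcal S^3$, this metric is $C^{3,1/2}$ in the coordinates $(U,\xi,w)$. The transition maps between these new charts are conformal and $C^{3,1/2}$, so they are $C^{4,1/2}$ by Lemma \ref{boot}(2).

For (3), approximate $\delta$ uniformly by smooth functions, and repeat the construction of a single chart for each of them. The functions $H$ converge locally uniformly, together with all their $x$-derivatives. By continuous dependence for the differential equations, the charts converge in $C^1$, the metrics \eqref{rosen} converge in $C^2$, and the metrics \eqref{three} converge in $C^3$. The conformal curvature is therefore still given by \eqref{curv}, transported to the new chart.

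With $y=x-\delta(u)$, the Hessian of $|y|^{-2}$ in $x$ is
\[8|y|^{-6}\,y\otimes y-2|y|^{-4}I.\]
When $n\geq4$, this is never a multiple of $I$. When $n=3$, we have $\partial_x^3y^{-2}=-24y^{-5}\neq0$. The term $-|x|^2$ in $H$ contributes nothing to \eqref{curv}, so (3) follows.
\end{proof}

\begin{theorem}\label{main}
For each $n\geq3$, there is a closed connected smooth $n$-manifold $M$ with a Lorentzian metric $g$, of class $C^{3,1/2}$ if $n=3$ and $C^{2,1/2}$ if $n\geq4$, such that the following hold.
\begin{enumerate}
\item The conformal curvature of $g$ vanishes nowhere.
\item There is a conformal flow on $M$, by diffeomorphisms of class $C^{k_n+1,1/2}$, that preserves no metric conformal to $g$ of class $C^\alpha$ with $\alpha>\frac12$.
\end{enumerate}
In particular, this flow and the conformal group of $(M,g)$ are essential, although no open subset of $M$ is conformally flat.
\end{theorem}
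\begin{proof}
Take $\varepsilon=1$ and the atlas of Proposition \ref{atlas}. This atlas admits a compatible smooth structure. Indeed, we can embed $M$ in a Euclidean space by a $C^{k_n+1,1/2}$ map, approximate the image in $C^1$ by a smooth submanifold \cite{Wh}, and project onto that submanifold along its normal bundle.

The local metrics of Proposition \ref{atlas} are conformal to one another on overlaps, with factors of class $C^{k_n,1/2}$. A partition of unity combines them into a metric $g$ of this class, and (1) follows from the conformal invariance of the curvature.

The vector field $X$ is complete because $M$ is closed. Its flow is a translation in each chart, so it has the regularity of the atlas, and it is conformal because it preserves $\hat g_1$. Suppose it preserves a metric conformal to $g$ of class $C^\alpha$, where we may assume $\frac12<\alpha\leq1$. In the new charts, this metric is $\sigma^{-2}g_1$ with $\sigma\in C^\alpha$. The two atlases are $C^1$-compatible, so $\sigma$ is also $C^\alpha$ in the coordinates $(u,x,v)$. This contradicts Proposition \ref{essential}.
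\end{proof}

\subsection{A remark on the exponent}\label{exponent}
By \eqref{curv}, the only component of the conformal curvature of $g_1$ has size a constant times $r^{-4}$ when $n\geq4$, and a constant times $r^{-5}$ when $n=3$. The invariant scale $r$ can thus be read off from the curvature and $X$, and any additional regularity of the curvature would pass to the invariant metric $\hat g_1$. The example works because computing the curvature costs two or three derivatives. For smooth metrics, that cost disappears, so a smooth counterexample would need a different mechanism.

\section{Applications to strong essentiality}

The flow in Theorem \ref{main} preserves the volume of the continuous metric $\hat g_1$, so it is not strongly essential. We now show that the two notions of essentiality already differ in the analytic category. We then give a non-flat example that is essential in the stronger sense.

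\subsection{Essential structures that are not strongly essential}
When $\varepsilon=0$, the rough function $\delta$ does not enter the conformal structure at all.

\begin{theorem}\label{weak}
For each $n\geq3$, there is a closed connected $n$-manifold with a real-analytic, conformally flat Lorentzian conformal structure that has an essential conformal flow, and whose full conformal group preserves a metric of class $C^{1/2}$ in the conformal class. Its conformal group is therefore essential but not strongly essential.
\end{theorem}
\begin{proof}
Give $M$ the analytic conformal structure pulled back from $\mathcal X$ by $D$. The flow of $X$ is essential by Proposition \ref{essential} with $\varepsilon=0$. It remains to show that every conformal transformation preserves $\hat g_0=Q/r^2$.

By Liouville's theorem, a lift of such a transformation to the universal cover corresponds under $D$ to an element $L\in\Orth(Q)$ normalizing $\Lambda=\rho(\tilde\Gamma)$. The plane $\Pi=\{p=0,\,x=0\}$ is an irreducible $\Lambda$-module, and we claim that it is the only irreducible submodule of dimension two. Let $\Pi'$ be such a submodule. Its projection to the $p$-coordinate is either zero or an isomorphism. In the first case, $\Pi'\subset\Pi^\perp$, and $\Lambda$ acts trivially on $\Pi^\perp/\Pi=E$, so $\Pi'=\Pi$. In the second case, the image of $\Pi'$ in $V\oplus E$ is the graph of a linear map $B$ with $B\gamma=B+\beta_\gamma$ for all $\gamma$. This is impossible because $\beta$ is nontrivial.

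Thus $L$ preserves $\Pi$ and $\Pi^\perp$, and it induces a map
\[(p,x)\mapsto(L_0p,\ Ox+Bp)\]
of $V\oplus E$, with $O$ orthogonal. If $\gamma p=\mu p$ with $\mu>1$, then Lemma \ref{graph} shows that $(p,\delta(p))$ is a $\mu$-eigenvector of $\rho(\gamma)$ on $V\oplus E$. Every eigenvector of an element of $\Lambda$ on $V\oplus E$ with eigenvalue greater than one arises this way. These vectors are permuted by $L$, and they are dense in the graph of $\delta$ because $\Gamma$ is a lattice. Hence $\delta(L_0p)=O\delta(p)+Bp$ for all $p\neq0$. It follows that $L$ preserves $r=|x-\delta(p)|$, and so it preserves $Q/r^2$.
\end{proof}

\subsection{Gluing two sprawls}\label{gluing}
Take a matrix in $\SL_2\mathbb Z$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$. Let $(x,y)$ be linear coordinates on $\mathbb T^2$ in which it acts by $(\lambda^{-1}x,\lambda y)$. On $\R\times\mathbb T^2$, the map
\[\varphi(u,x,y)=(\lambda^{-3}u,\ \lambda^{-1}x,\ \lambda y)\]
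is a homothety of the metric $\dd x^2+2\,\dd u\,\dd y+H(u)\,\dd y^2$ whenever $H(\lambda^{-3}u)=\lambda^{-4}H(u)$. The iterates of any neighborhood of the attracting torus $u=0$ sweep out all of $\R\times\mathbb T^2$, which thus plays the role of the sprawl of that neighborhood.

To get a closed manifold, we attach a second copy in which the torus is repelling, as \cite{Er} does with two sprawls in projective geometry. The coordinates $x$ and $y$ must exchange roles in the second copy. This cannot be done with the flat choice $H=0$, since $\partial_y$ would be null in one copy and spacelike in the other. It can be done with $H=|u|^{4/3}$.

\begin{theorem}\label{torus}
The three-torus carries a Lorentzian metric of class $C^{1,1/3}$ with a strongly essential conformal group. Away from two embedded tori, the conformal structure is real-analytic and its Cotton tensor vanishes nowhere.
\end{theorem}
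\begin{proof}
On two copies of $\R\times\mathbb T^2$, consider the $C^{1,1/3}$ Lorentzian metrics
\begin{align*}
g_+&=\dd x^2+2\,\dd u\,\dd y+|u|^{4/3}\dd y^2,\\
g_-&=\dd y'^2+2\,\dd u'\,\dd x'+|u'|^{4/3}\dd x'^2.
\end{align*}
Let $t$ be the real cube root of $u$, and glue the sets $u\neq0$ and $u'\neq0$ by
\[u'=1/u,\qquad x'=x+3t,\qquad y'=y-3/t.\]
The result is an analytic principal $\mathbb T^2$-bundle over the circle $\R\cup\{\infty\}$, so it is a three-torus. Completing the square on the overlap gives
\begin{align*}
g_+&=\dd x^2+t^4\dd y'^2-9\,\dd t^2,\\
g_-&=\dd y'^2+t^{-4}\dd x^2-9\,\dd(1/t)^2=t^{-4}g_+.
\end{align*}
A partition of unity therefore gives a $C^{1,1/3}$ metric that is conformal to $g_\pm$ in the two charts.

On the overlap, $g_+$ is the product of a line with a surface whose Gaussian curvature is a nonzero multiple of $t^{-2}$. The Cotton tensor of such a product vanishes only at critical points of the Gaussian curvature, and here there are none.

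Finally, $\varphi$ sends $t$ to $\lambda^{-1}t$, so in the second chart it is
\[(u',x',y')\mapsto(\lambda^3u',\ \lambda^{-1}x',\ \lambda y').\]
It therefore extends to an analytic diffeomorphism of the three-torus, with $\varphi^*g_\pm=\lambda^{\mp2}g_\pm$. The open set $\{1<u<\lambda^3\}$ is disjoint from all its images under nonzero powers of $\varphi$, so every finite $\varphi$-invariant measure vanishes on it.
\end{proof}

\end{document}
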